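\documentclass[10pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\car}[1]{\mathbf{1}_{#1}}
\newcommand{\Ha}{\mathcal{H}^1}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BMO}{\mathrm{BMO}}

\numberwithin{equation}{section}

\title{Entropy solutions to the two-dimensional Riemann problem for macroscopic IPM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Macroscopic IPM is the nonlocal conservation law proposed by Otto for the coarse-grained evolution of the unstable Muskat problem. We prove that it has a global self-similar entropy solution for every bounded initial density which is constant along rays. No smallness, regularity or Rayleigh-Taylor condition is required. In particular, we obtain entropy solutions in the partially unstable regime, starting from turned wedges of any angle and from junctions of any number of fluids. Far from the vertex, the mixing zone opens at an explicit rate along the unstable rays, while the other rays remain asymptotically sharp. The key step is a strong compactness theorem, which combines the div-curl lemma with a topological argument on the characteristics of the pressure gradient.
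\end{abstract}

\section{Introduction and main results}\label{sec:intro}

An incompressible fluid of variable density and constant viscosity, moving under gravity through a homogeneous 2D porous medium, is described in suitable units by the \textbf{IPM} (Incompressible Porous Media) system
\begin{equation}\label{IPM}
\pa_t\rho+\nabla\cdot(\rho v)=0,\qquad \nabla\cdot v=0,\qquad v=-\nabla p-\rho e_2 .
\end{equation}
Here $\rho$ is the density, $v$ the velocity, $p$ the pressure and $e_2=(0,1)$. In the Muskat problem the initial density $\rho^\circ$ jumps across a curve. Let $n$ be a unit normal to the curve and $\rho_\pm$ the densities on the sides $\pm n$. The interface is called stable where the Rayleigh-Taylor function
\begin{equation}\label{sigma}
\sigma:=-(\rho_+-\rho_-)n_2
\end{equation}
is positive, and unstable where it is negative. The problem is locally well-posed in the first case \cite{CCG11} and ill-posed in the second \cite{SCH04}. Moreover, a stable graph can turn over and later lose its smoothness \cite{CCFGL12,CCFG13}.

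In the unstable regime, convex integration produces weak solutions in which the two fluids mix in a zone around the interface. After \cite{CFG11}, this was done by Sz\'ekelyhidi \cite{Sz12} for the flat interface, and in \cite{CCF21,FS18,NS21} for graphs (see \cite{LM26} for different viscosities). Castro, Faraco and Mengual \cite{CFM22} reached the partially unstable regime, where $\sigma$ changes sign, by localizing the mixing zone near the unstable part of a bubble or a turned interface. In these constructions the coarse-grained density comes from an ansatz, and the growth-rate of the mixing zone is a free parameter. They leave open which macroscopic evolution should be expected.

The main candidate is due to Otto \cite{Otto99}. He relaxed a minimizing movement scheme for \eqref{IPM}, which formally leads to \textbf{macroscopic IPM}
\begin{equation}\label{MIPM}
\pa_t\rho+\nabla\cdot(\rho v+\rho^2e_2)=0,\qquad \nabla\cdot v=0,\qquad v=-\nabla p-\rho e_2,
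\end{equation}
to be supplemented with Kruzhkov's entropy condition \cite{Kru70}. For the flat interface, \eqref{MIPM} is Burgers' equation and the scheme converges to its entropy solution \cite{Otto99,GO13}. Castro, Faraco and Gebhard \cite{CFG25} showed that \eqref{MIPM} also describes the subsolutions that dissipate potential energy at the maximal rate. They constructed entropy solutions for a short time when the interface is an analytic, fully unstable graph. They point out that no general existence theory is available, because $v$ is a singular integral of $\rho$, and they ask about other initial densities and about interfaces which are not graphs, such as those of \cite{CFM22}.

In this paper we solve the existence question for the \textbf{Riemann problem}, that is, for all data
\begin{equation}\label{data}
\rho^\circ\in L^\infty(\R^2),\qquad \rho^\circ(\lambda x)=\rho^\circ(x)\quad\text{for all }\lambda>0 .
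\end{equation}
These are the data invariant under the scaling of \eqref{IPM} and \eqref{MIPM} that preserves the densities. They include corners of any angle and orientation, and junctions of several fluids. The model of a partially unstable interface is the \textbf{turned wedge}, in which the heavy fluid fills $\{|x_2|<ax_1\}$ for some $a>0$. Its upper side is stable and its lower side is unstable.

\begin{thm}\label{thm:1}
For every $\rho^\circ$ satisfying \eqref{data} there exists a global entropy solution to \eqref{MIPM} starting from $\rho^\circ$, of the form
\begin{equation}\label{selfsimilar}
\rho(t,x)=R(x/t),\qquad v(t,x)=V(x/t),
\end{equation}
with $\|R\|_{L^\infty}\leq\|\rho^\circ\|_{L^\infty}$ and $V\in\BMO(\R^2)$.
\end{thm}

Entropy solutions are defined in Section \ref{sec:profiles}. The second theorem locates the mixing zone away from the vertex.

\begin{thm}\label{thm:2}
Let \eqref{selfsimilar} be any entropy solution starting from \eqref{data} with $V\in\BMO(\R^2)$. Let $\tau$ be a unit vector and $n=\tau^\perp$. Assume that $\rho^\circ(x)\to\rho_\pm$ as $x\to\tau$ with $\pm x\cdot n>0$. Then there are vectors $\xi_L=O(\log L)$ such that
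$$R(L\tau+\xi_L+z)\to W(z\cdot n)\quad\text{in }L^1_\loc(\R^2)\text{ as }L\to\infty .$$
If $\sigma<0$, then $W$ is the rarefaction wave
$$W(s)=\begin{cases}
\rho_-, & s\leq 2n_2\rho_-,\\
s/(2n_2), & 2n_2\rho_-\leq s\leq 2n_2\rho_+,\\
\rho_+, & s\geq 2n_2\rho_+ .
\end{cases}$$
If $\sigma\geq0$, then $W$ is the sharp interface $W(s)=\rho_\pm$ for $\pm(s-n_2(\rho_++\rho_-))>0$.
\end{thm}

\begin{rem}
To our knowledge, Theorem \ref{thm:1} gives the first entropy solutions for an interface with both a stable and an unstable part, and the first global ones for an unstable interface which is not flat. For the classical Muskat equation, self-similar solutions starting from stable corners of small slope were constructed in \cite{GGNP22}. In Section \ref{sec:cones} we extend Theorem \ref{thm:1} to axisymmetric cones in every dimension.
\end{rem}

\begin{rem}
If $|\rho^\circ|=1$, the momentum $m=\rho v-(1-\rho^2)e_2$ turns $(\rho,v,m)$ into a non-strict subsolution to IPM in the sense of \cite{Sz12,CFG25}. By Theorem \ref{thm:2}, its asymptotic growth-rate is $c=2|n_2|$ along unstable rays and $c=0$ along the others. For comparison, the construction in \cite{CFM22} admits any $0<c<1+|n_2|$ at an unstable point. Here both the localization and the rate are dictated by the equation.
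\end{rem}

\begin{rem}
Since $\rho$ does not decay, Darcy's law determines $v(t)\in\BMO$ only up to a constant vector. Changing this vector amounts to a time-dependent translation of the solution. The shift $\xi_L$ reflects the logarithmic singularity of the velocity at a corner, which is also responsible for the moving corners in \cite{GGHP24}.
\end{rem}

\begin{rem}
We do not prove uniqueness, nor that Otto's scheme converges to these solutions. We also do not obtain entropy solutions for general data, such as smooth bubbles. Our argument uses in an essential way that the profile depends on only two variables.
\end{rem}

Let us describe the difficulties. For a local scalar conservation law, the Riemann problem can be solved with Kruzhkov's $L^1$ contraction. No such estimate is known for \eqref{MIPM}. Neither can one rely on genuine nonlinearity. Indeed, every pattern of vertical stripes $\rho=\rho(x_1)$, $v=-\rho e_2$ is a stationary entropy solution, so bounded families of entropy solutions are not compact. The problem is to show that approximate solutions do not create such stripes at finer and finer scales.

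Our starting point is that Kruzhkov's inequalities for \eqref{MIPM} can be written as
\begin{equation}\label{gradient}
\pa_t(\rho-k)_\pm-\nabla\cdot\big((\rho-k)_\pm\nabla(p-kx_2)\big)\leq0,\qquad k\in\R .
\end{equation}
Thus the excess and the deficit of density with respect to any level $k$ are carried by one and the same gradient field. In the variable $y=x/t$, these inequalities have an absorption term and no sources. The div-curl lemma then shows that the pressure gradient is compact, and that the density can oscillate only where the characteristics are vertical. This set may have positive measure, and compensated compactness says nothing more about it.

To rule out the remaining oscillations we follow the excess and the deficit back to a large circle. The velocity is only in $\BMO$ and has no classical flow, so we use Smirnov's decomposition into curves \cite{Smi94}. Oscillations would make the curves of the two families interlace. A winding number argument shows that in the plane this can happen only if both families are already present at the same points of the circle. Because of the absorption term, the set of oscillations must then grow almost quadratically. This is impossible, since the set where the characteristics are vertical is too thin.

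Several ingredients are borrowed from earlier work. The analysis of the Young measure follows the method of Tartar \cite{Tar79}. The scale-invariant viscosity is that of Dafermos \cite{Daf73}, and large self-similar solutions were obtained by a fixed point argument for the Navier-Stokes equations in \cite{JS14}. Planar topology is central to the study of rough transport in \cite{ABC14,BG16}, and non-crossing properties of Lagrangian representations are exploited in \cite{BB20,Mar22}. Our field is unbounded and does not come with a Hamiltonian, so we prove the statement we need directly.\\

\textbf{Organization of the paper}.
In Section \ref{sec:profiles} we define entropy solutions, derive the inequalities for the profile and state the compactness theorem. Its proof occupies Sections \ref{sec:young} and \ref{sec:char}. In Section \ref{sec:existence} we construct approximate profiles. Section \ref{sec:main} contains the proofs of Theorems \ref{thm:1} and \ref{thm:2} and the extension to higher dimensions.\\

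\textbf{Notation}.
\begin{itemize}
\item (Vectors) We write $a^\perp=(-a_2,a_1)$ and $a\times b=a_1b_2-a_2b_1$, so that $\nabla\times a$ is the scalar curl. For $s\in\R$ we set $s_\pm=\max(\pm s,0)$.
\item (Sets and functions) $B_r$ is the open ball of radius $r$ centered at the origin, and $\Ha$ is the length measure. We fix a Borel representative of every function, continuous whenever there is one. We denote by $\phi_\delta$ a standard radial mollifier supported in $B_\delta$.
\end{itemize}

\section{The entropy condition and the profile}\label{sec:profiles}

\subsection{Entropy solutions}

Set $u:=v+\rho e_2=-\nabla p$. The flux of the entropy $(\rho-k)_\pm$ for \eqref{MIPM} is
$$(\rho-k)_\pm\big(v+(\rho+k)e_2\big)=(\rho-k)_\pm(u+ke_2),$$
which explains \eqref{gradient}.

\begin{defi}
A pair $\rho\in L^\infty((0,\infty)\times\R^2)$, $v\in L^1_\loc([0,\infty)\times\R^2)$ is an \textbf{entropy solution} to \eqref{MIPM} starting from $\rho^\circ$ if $\nabla\cdot v=0$, $\nabla\times u=0$ and
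\begin{equation}\label{entropy}
\int_0^\infty\!\!\int_{\R^2}(\rho-k)_\pm\big(\pa_t\varphi+(u+ke_2)\cdot\nabla\varphi\big)\dif x\dif t
+\int_{\R^2}(\rho^\circ-k)_\pm\varphi(0,x)\dif x\geq0
\end{equation}
for both signs, all $k\in\R$ and all $0\leq\varphi\in C_c^\infty(\R^3)$.
\end{defi}

Taking $|k|$ large gives the weak form of \eqref{MIPM} with datum $\rho^\circ$. Integrating in $k$ gives the inequality for every convex entropy.

\subsection{Self-similar profiles}

For a solution of the form \eqref{selfsimilar} we put $y=x/t$ and $U:=V+Re_2$. For any function $\eta$ we have $t\pa_t\eta(\rho)=-\nabla_y\cdot(y\,\eta(R))+2\eta(R)$. Hence, for $t>0$, the entropy condition reads as
\begin{equation}\label{profile}
\nabla\cdot\big((R-k)_\pm(U+ke_2-y)\big)+2(R-k)_\pm\leq0 .
\end{equation}
By the John-Nirenberg inequality, every $V\in\BMO$ satisfies
\begin{equation}\label{growth}
\Big(\fint_{B_r}|V|^4\dif y\Big)^{1/4}\leq C_0(1+|\log r|),\qquad r>0,
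\end{equation}
with $C_0\lesssim\|V\|_{\BMO}+|\fint_{B_1}V|$. The heart of the paper is the following result.

\begin{thm}[Compactness of profiles]\label{thm:compact}
Let $|R_j|\leq1$, and let $V_j$ be divergence-free fields satisfying \eqref{growth} with a common constant. Set $U_j=V_j+R_je_2$. Assume that $\nabla\times U_j\to0$ in $H^{-1}_\loc(\R^2)$ and that, for both signs and every $k\in\R$,
\begin{equation}\label{approx}
\nabla\cdot\big((R_j-k)_\pm(U_j+ke_2-y)\big)+2(R_j-k)_\pm\leq \mathcal{E}_j^{k,\pm},
\end{equation}
where $\mathcal{E}_j^{k,\pm}\to0$ in $H^{-1}_\loc(\R^2)$. Then a subsequence of $(R_j,V_j)$ converges in $L^2_\loc(\R^2)$.
\end{thm}

Nothing is assumed about the behavior of $R_j$ at infinity.

\section{The Young measure}\label{sec:young}

We will use two classical facts \cite{Tar79,Mur81}.
\begin{itemize}
\item (Div-curl lemma) If $F_j\rightharpoonup F$ and $G_j\rightharpoonup G$ in $L^2_\loc$, and if $\nabla\cdot F_j$ and $\nabla\times G_j$ are precompact in $H^{-1}_\loc$, then $F_j\cdot G_j\to F\cdot G$ in distributions. In the plane it follows that $F_j\times G_j\to F\times G$ when both divergences are precompact.
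\item (Murat's lemma) Let $T_j$ be bounded in $W^{-1,4}_\loc$. If $T_j$ is the sum of a precompact sequence in $H^{-1}_\loc$ and a locally bounded sequence of measures, then $T_j$ is precompact in $H^{-1}_\loc$.
\end{itemize}
The decomposition in Murat's lemma is available whenever $T_j\leq\mathcal{E}_j\to0$ in $H^{-1}_\loc$, because a bounded sequence of nonnegative distributions is a locally bounded sequence of measures.

Assume the hypotheses of Theorem \ref{thm:compact}. After passing to a subsequence, $(R_j,U_j)$ converges weakly to some $(R,U)$ and generates a Young measure $\nu_y$ on $[-1,1]\times\R^2$. We denote its variables by $(\varrho,w)$ and the average with respect to $\nu_y$ by $\langle\cdot\rangle$. By \eqref{growth}, $\nu_y$ represents the weak limits of all continuous functions with quadratic growth in $w$.

\begin{proposition}\label{prop:young}
It holds that $U_j\to U$ in $L^2_\loc$. Moreover, $\nu_y$ is a Dirac mass for a.e.~$y$ outside
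$$Z:=\{y\in\R^2\,:\,U_1(y)=y_1\}.$$
\end{proposition}

\begin{proof}
\textit{Step 1. Commutation relations}.
Let $A_k^\pm:=(\varrho-k)_\pm(w+ke_2-y)$. By \eqref{approx} and Murat's lemma, these fields, evaluated at $(R_j,U_j)$, have precompact divergence in $H^{-1}_\loc$. Notice that $A_k^+\times A_l^-$ vanishes identically if $l\leq k$. The div-curl lemma gives, for a.e.~$y$,
\begin{align}
\langle A_k^+\rangle\times\langle A_l^-\rangle&=0\qquad\text{for }l\leq k,\label{com:1}\\
\langle A_k^\pm\cdot(w-U)\rangle&=0,\label{com:2}\\
\langle(w-\varrho e_2)\cdot(w-U)\rangle&=0.\label{com:3}
\end{align}
These relations hold first for rational $k,l$, and then for all real $k,l$ by continuity. Fix such a point $y$. Let $[k_-,k_+]$ be the smallest closed interval on which the law of $\varrho$ is concentrated. If $k_-=k_+$, then \eqref{com:3} says that $\langle|w-U|^2\rangle=0$, so $\nu_y$ is a Dirac mass. From now on we assume that $k_-<k_+$.

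\textit{Step 2. The point $y$ belongs to $Z$}.
Suppose that $\langle A_k^+\rangle=0$ for some $k<k_+$. Then $U$ can be replaced in \eqref{com:2} by any constant vector. Choosing $y-ke_2$ we get
$$\langle(\varrho-k)_+|w+ke_2-y|^2\rangle=0 .$$
Thus $w=y-ke_2$ almost surely on $\{\varrho>k\}$, a set of positive mass. This can happen for at most one $k<k_+$. In the same way, $\langle A_l^-\rangle$ vanishes for at most one $l>k_-$.

We may therefore choose $k_-<l<k<k_+$ such that $a:=\langle A_l^-\rangle$ and $\langle A_k^+\rangle$ are nonzero. By \eqref{com:1} these two vectors are parallel. By \eqref{com:1} again, both $\langle A_s^+\rangle$ and $\langle A_s^-\rangle$ are multiples of $a$ for every $s\in(l,k)$. Hence, so is their difference
$$\langle A_s^+\rangle-\langle A_s^-\rangle=\langle\varrho(w-y)\rangle+s(Re_2-U+y)-s^2e_2 .$$
All the coefficients of this polynomial are then multiples of $a$. The quadratic one shows that $a$ is vertical, and the linear one then gives $U_1=y_1$.

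\textit{Step 3. The pressure gradient does not oscillate}.
Let $k_*:=y_2-U_2$. By Step 2 we have $w+k_*e_2-y=w-U$. Adding the two relations \eqref{com:2} with $k=k_*$, we obtain $\langle|\varrho-k_*||w-U|^2\rangle=0$. Therefore, by \eqref{com:3},
$$\langle|w-U|^2\rangle=\langle\varrho(w_2-U_2)\rangle=\langle(\varrho-k_*)(w_2-U_2)\rangle=0 .$$
We have shown that $w=U$ almost surely for a.e.~$y$. Since $U_j$ is bounded in $L^4_\loc$, this gives the strong convergence.
\end{proof}

We can now pass to the limit in \eqref{approx}. As $U$ is curl-free, $U=-\nabla P$ for some $P\in W^{1,4}_\loc$. The functions
$$g_k:=\langle(\varrho-k)_+\rangle,\qquad h_k:=\langle(\varrho-k)_-\rangle$$
satisfy
\begin{equation}\label{gh}
\nabla\cdot(g_kb_k)+2g_k\leq0,\qquad\nabla\cdot(h_kb_k)+2h_k\leq0,
\end{equation}
where
$$b_k:=U+ke_2-y=-\nabla\big(P-ky_2+\tfrac12|y|^2\big).$$
We have $g_kh_k>0$ at $y$ exactly when $k_-<k<k_+$. It remains to show that $g_k$ and $h_k$ cannot overlap.

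\section{The characteristics}\label{sec:char}

The next proposition says that any overlap inside a ball must be supplied by an overlap on its boundary.

\begin{proposition}\label{prop:overlap}
Let $b=-\nabla\Pi$ with $\Pi\in W^{1,4}_\loc(\R^2)$, and let $\kappa>0$. Let $g,h\in L^\infty_\loc(\R^2)$ be nonnegative and satisfy
$$\nabla\cdot(gb)+\kappa g\leq0,\qquad\nabla\cdot(hb)\leq0 .$$
Then $f:=g\car{\{hb\neq0\}}$ satisfies, for a.e.~$r>0$,
\begin{equation}\label{overlap}
\kappa\int_{B_r}f\dif y\leq\int_{\pa B_r}f|b|\dif\Ha .
\end{equation}
\end{proposition}

\subsection{Decomposition into arcs}\label{sec:arcs}

By an arc we mean an oriented, simple, compact curve $\gamma$ of finite length. We denote its unit tangent by $\tau_\gamma$. For a measure $\m$ on the space of arcs, $\m^{\mathrm{in}}$ and $\m^{\mathrm{out}}$ are the laws of the initial and of the final point. We use the following case of \cite[Theorem C]{Smi94}, see also \cite{PS12}.

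\begin{thm}[Smirnov]\label{thm:smirnov}
Let $J\in L^1(\R^2;\R^2)$ be such that $\nabla\cdot J$ is a finite measure. Assume that the only divergence-free field of the form $\theta J$, with $\theta$ measurable and $0\leq\theta\leq1$, is zero. Then there is a finite Borel measure $\m$ on the space of arcs such that
\begin{equation}\label{smirnov}
J\dif y=\int\tau_\gamma\,\Ha|_\gamma\dif\m(\gamma),\qquad|J|\dif y=\int\Ha|_\gamma\dif\m(\gamma),
\end{equation}
and such that $\m^{\mathrm{in}}$ and $\m^{\mathrm{out}}$ are the positive and the negative part of $\nabla\cdot J$.
\end{thm}

Under the hypotheses of Proposition \ref{prop:overlap}, $\nabla\cdot(gb)$ is a Radon measure. By mollification and Fubini's theorem, for a.e.~$r$ the ball $B=B_r$ satisfies $b\in L^1(\pa B)$ and
\begin{equation}\label{gauss}
\nabla\cdot(\car{B}gb)=\car{B}\nabla\cdot(gb)-g\,(b\cdot\tfrac{y}{r})\,\Ha|_{\pa B},
\end{equation}
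together with the same identity for $h$. We fix such a ball.

Theorem \ref{thm:smirnov} applies to $J=\car{B}gb$. Indeed, if $\theta J$ is divergence-free, testing it against $\Pi$ gives $\int_B\theta g|b|^2=0$. Let $\m_g$ be the resulting measure, and define $\m_h$ in the same way. By \eqref{gauss},
\begin{equation}\label{inout}
\m_g^{\mathrm{in}}=g\,(b\cdot\tfrac yr)_-\Ha|_{\pa B},\qquad
\m_h^{\mathrm{in}}=h\,(b\cdot\tfrac yr)_-\Ha|_{\pa B},\qquad
\m_g^{\mathrm{out}}\geq\kappa g\car{B}\dif y .
\end{equation}
In particular, almost every arc starts on $\pa B$. Both measures have the following properties.
\begin{itemize}
\item[(a)] Given a Lebesgue null set, almost every arc meets it in a set of zero length. Almost every arc lies in $\bar B$.
\item[(b)] On almost every arc, $b\neq0$ and $\tau_\gamma=b/|b|$ at $\Ha$-a.e.~point.
\item[(c)] The continuous function $\Pi$ is strictly decreasing along almost every arc.
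\end{itemize}
Property (a) follows from the second identity in \eqref{smirnov}. For (b), integrate $b/|b|$ against the first identity and compare with the total mass in the second. For (c), notice that
$$\iint_\gamma|\phi_\delta*b-b|\dif\Ha\dif\m=\int|J||\phi_\delta*b-b|\dif y\to0,$$
and that $\phi_\delta*\Pi\to\Pi$ locally uniformly. Passing to a subsequence, we see that on almost every arc the drop of $\Pi$ along any subarc equals the integral of $|b|$ over it.

If $\m_i\leq\m_g$ or $\m_i\leq\m_h$, then by (b) the identities \eqref{smirnov} hold for $\m_i$ with a field $J_i=g_ib$, where $0\leq g_i\leq C\car{B}$. Moreover,
\begin{equation}\label{test}
\int J_i\cdot\nabla\zeta\dif y=\int\zeta\dif\m_i^{\mathrm{out}}-\int\zeta\dif\m_i^{\mathrm{in}}
\end{equation}
for smooth $\zeta$, and hence for all $\zeta\in W^{1,4}_\loc$.

\subsection{Separation of the arcs}

\begin{lemma}\label{lemma:separation}
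Let $\m_1\leq\m_h$ and $\m_2\leq\m_g$ be concentrated on arcs starting in two disjoint Borel sets $X_1,X_2\subset\pa B$. Let $S$ be the set where the absolutely continuous part of $\m_2^{\mathrm{out}}$ has positive density. Then $J_1=0$ a.e.~on $S$.
\end{lemma}

\begin{proof}
\textit{Step 1. Reductions}.
If $\m_1$ and $\m_2$ are split into countably many pieces, it suffices to prove the claim for each pair of pieces. By inner regularity of $\m_i^{\mathrm{in}}$, we may thus assume that $X_1$ and $X_2$ are compact. Splitting once more, we may assume that they are disjoint closed subarcs of the circle.

Define
$$\omega_\delta(y):=\int\phi_\delta(z-y)|J_2(z)-J_2(y)|\dif z .$$
Then $\omega_\delta\to0$ in $L^2$, and so $\iint_\gamma\omega_\delta\dif\Ha\dif\m_1=\int|J_1|\omega_\delta\to0$. From now on $\delta\to0$ along a sequence for which
\begin{equation}\label{omega}
\int_\gamma\omega_\delta\dif\Ha\to0
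\end{equation}
for $\m_1$-a.e.~$\gamma$. We call an arc \emph{regular} if:
\begin{itemize}
\item it starts in $X_1$ and lies in $\bar B$;
\item it satisfies (b), (c) and \eqref{omega};
\item it meets in zero length both $\pa B$ and the set of points of $S$ which are not density points of $S$.
\end{itemize}
By (a), $\m_1$-a.e.~arc is regular.

\textit{Step 2. A loop}.
Let $\gamma,\gamma'$ be regular arcs with $\Ha(\gamma\cap\gamma')=0$ whose final points lie in a ball $Q$, and let $\lambda>\max_{\bar Q}\Pi$. We claim that
\begin{equation}\label{claim}
\Ha\big(\gamma\cap S\cap\{\Pi>\lambda\}\big)=0 .
\end{equation}
Let $\ell$ be the closed curve which runs along $\gamma$, then along the segment joining the two final points, then backwards along $\gamma'$, and finally along an outer path. The outer path consists of two radial segments from $\pa B_r$ to $\pa B_{2r}$ and a subarc of $2X_1$. Let $N$ be the winding number of $\ell$. It is an integer-valued $BV$ function with compact support, it is locally constant off $\ell$, and $\nabla N$ is the sum of the measures $\tau^\perp\Ha$ over the oriented pieces of $\ell$. Set $N_\delta:=\phi_\delta*N$ and
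$$\zeta_\delta:=\min(|N_\delta|,1)\,(\Pi-\lambda)_+ .$$
Since $J_2\cdot\nabla\Pi=-g_2|b|^2\leq0$, the identity \eqref{test} yields
\begin{equation}\label{key}
\int\zeta_\delta\dif\m_2^{\mathrm{out}}\leq\int\zeta_\delta\dif\m_2^{\mathrm{in}}+\int(\Pi-\lambda)_+|J_2\cdot\nabla N_\delta|\dif z .
\end{equation}
Let us check that both terms on the right-hand side tend to zero.

The measure $\m_2^{\mathrm{in}}$ is absolutely continuous with respect to $\Ha|_{X_2}$, and $\Ha(\ell\cap X_2)=0$. If $y\in X_2\setminus\ell$, the ray $\{sy:s\geq1\}$ does not meet $\ell$, so $N=0$ near $y$. Hence the first term tends to zero by dominated convergence.

For the second term we use
$$|J_2(z)\cdot\nabla N_\delta(z)|\leq\int_\ell\phi_\delta(z-y)\,|J_2(z)\times\tau(y)|\dif\Ha(y),$$
where the integral is the sum over the pieces of $\ell$.
\begin{itemize}
\item On $\gamma$ and $\gamma'$ we have $J_2(y)\times\tau(y)=0$ by (b). Their contribution is at most $C\int_{\gamma\cup\gamma'}\omega_\delta\dif\Ha$, which tends to zero.
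\item The segment lies in $Q$. It does not contribute for small $\delta$, because $(\Pi-\lambda)_+$ vanishes near $\bar Q$.
\item Only two pieces of the outer path, each of length $\delta$, lie within distance $\delta$ of $B$. Since $\phi_\delta*|J_2|\leq C\delta^{-1/2}\|J_2\|_{L^4}$, they contribute $O(\delta^{1/2})$.
\end{itemize}
As $N_\delta\to N$ a.e., Fatou's lemma applied to \eqref{key} shows that
\begin{equation}\label{empty}
S\cap\{N\neq0\}\cap\{\Pi>\lambda\}\quad\text{is Lebesgue null}.
\end{equation}

The set $\gamma\cap\{\Pi>\lambda\}$ meets the other pieces of $\ell$ in zero length. Thus $|\nabla N|$ coincides with $\Ha$ on it. The derivative of a $BV$ function does not charge sets of finite length outside the jump set \cite[Section 3.9]{AFP00}. Hence $\Ha$-a.e.~point of $\gamma\cap\{\Pi>\lambda\}$ is a jump point of $N$. At such a point one of the two one-sided limits of $N$ is nonzero, so $\{N\neq0\}$ has lower density at least $1/2$. Since $\{\Pi>\lambda\}$ is open, \eqref{empty} shows that the point is not a density point of $S$. As $\gamma$ is regular, \eqref{claim} follows.

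\textit{Step 3. Conclusion}.
Let $\gamma$ be a regular arc whose final point $y_*$ lies in the support of $\m_1^{\mathrm{out}}$. This holds for $\m_1$-a.e.~arc. For every ball $Q$ centered at $y_*$, the arcs ending in $Q$ have positive $\m_1$ measure. Since $\gamma$ is Lebesgue null, (a) provides among them a regular arc $\gamma'$ with $\Ha(\gamma\cap\gamma')=0$. Shrinking $Q$, we obtain \eqref{claim} for every $\lambda>\Pi(y_*)$. By (c), this means that $\Ha(\gamma\cap S)=0$. Integrating with respect to $\m_1$ gives $\int_S|J_1|=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:overlap}]
Let $X_1=\pa B\cap\{h>0\}$ and $X_2=\pa B\setminus X_1$. Split $\m_g=\m'+\m_2$ according to whether the arc starts in $X_1$ or in $X_2$. By \eqref{inout}, $\m_1:=\m_h$ is concentrated on arcs starting in $X_1$, and $J_1=\car{B}hb$. By Lemma \ref{lemma:separation}, the absolutely continuous part of $\m_2^{\mathrm{out}}$ vanishes on $B\cap\{hb\neq0\}$. The last inequality in \eqref{inout} then gives $(\m')^{\mathrm{out}}\geq\kappa f\car{B}\dif y$. Comparing total masses,
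$$\kappa\int_Bf\dif y\leq\m_g^{\mathrm{in}}(X_1)=\int_{X_1}g\,(b\cdot\tfrac yr)_-\dif\Ha\leq\int_{\pa B}f|b|\dif\Ha,$$
which is \eqref{overlap}.
\end{proof}

\subsection{Absence of oscillations}\label{sec:absence}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Fix $k\in(-1,1)$. By \eqref{gh}, Proposition \ref{prop:overlap} applies with $\kappa=2$ to $f=g_k\car{\{h_kb_k\neq0\}}$. Let $G(r):=\int_{B_r}f$. We claim that $G\equiv0$.

We have $0\leq f\leq2$, and $f=0$ a.e.~outside $Z$ by Proposition \ref{prop:young}. A point of $Z$ satisfies either $|y_1|\leq r^{1/2}$ or $|U|>r^{1/2}$. Since $U$ inherits a bound of the form \eqref{growth}, for $r\geq1$ we get
\begin{equation}\label{thin}
G(r)\leq2|Z\cap B_r|\leq8r^{3/2}+2r^{-2}\int_{B_r}|U|^4\dif y\lesssim r^{3/2}.
\end{equation}
On the other hand, for $r\geq8$ we have $|b_k|\leq\frac54r+|U|\car{\{|U|>r/8\}}$ on $\pa B_r$. Thus \eqref{overlap} gives
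$$2G(r)\leq\tfrac54rG'(r)+E(r),\qquad E(r):=2\int_{\pa B_r}|U|\car{\{|U|>r/8\}}\dif\Ha .$$
By \eqref{growth},
$$\int_8^\infty E\dif r\lesssim\int_{|y|>8}|U|^4|y|^{-3}\dif y<\infty .$$
The differential inequality implies $(r^{-8/5}G)'\geq-r^{-13/5}E$, and $r^{-8/5}G(r)\to0$ by \eqref{thin}. Integrating from $r$ to $\infty$ we obtain $G(r)\lesssim1/r$. Since $G$ is nonnegative and nondecreasing, the claim follows.

Therefore, at a.e.~$y$ we have $g_kh_kb_k=0$ for all rational $k\in(-1,1)$. If $k_-<k_+$ at such a point, then $g_kh_k>0$ for every $k\in(k_-,k_+)$, while $b_k(y)=0$ for at most one $k$. This is a contradiction. Hence $\nu_y$ is a Dirac mass for a.e.~$y$, and $(R_j,V_j)$ converges in $L^2_\loc$.
\end{proof}

\section{Existence of approximate profiles}\label{sec:existence}

In this section $\rho^\circ$ satisfies \eqref{data} with $|\rho^\circ|\leq1$, and $0<\eps<1$.

\subsection{Regularization}\label{sec:reg}

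Fix a radial $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$, and let $\chi_\eps(y)=\chi(\eps y)$. We cut off a smooth divergence-free field $a$ by
$$\mathcal{C}_\eps a:=\nabla^\perp(\chi_\eps\psi),\qquad\psi(y):=\int_0^1y\times a(sy)\dif s .$$
The field $\mathcal{C}_\eps a$ is divergence-free, it is supported in $B_{2/\eps}$, and it equals $a$ on $B_{1/\eps}$. Moreover,
\begin{equation}\label{cutoff}
|\mathcal{C}_\eps a(y)|\leq|a(y)|+C\int_0^1|a(sy)|\dif s .
\end{equation}
By Minkowski's inequality, $\mathcal{C}_\eps$ preserves \eqref{growth} up to a universal factor.

Let $\mathcal{T}:=-\nabla^\perp\Delta^{-1}\pa_1$ be the operator given by Darcy's law. It is a Calder\'on-Zygmund operator, so $\|\mathcal{T}f\|_{\BMO}\lesssim\|f\|_{L^\infty}$ for $f\in C_c^\infty$. Given a continuous function $R$, let $\hat R$ be its truncation to $[-1,1]$ and let $f=\phi_\eps*(\chi_\eps\hat R)$. We define
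$$V_\eps[R]:=\mathcal{C}_\eps\Big(\mathcal{T}f-\fint_{B_1}\mathcal{T}f\Big),\qquad
e^\eps:=\mathcal{C}_\eps e_2,\qquad
F_\eps[R]:=\hat R\,V_\eps[R]+\hat R^2e^\eps .$$
The field $V_\eps[R]$ is smooth and satisfies \eqref{growth} uniformly in $\eps$ and $R$, and $|e^\eps|\leq C$. The flux $F_\eps[R]$ is supported in $B_{2/\eps}$ and bounded by a constant depending only on $\eps$.

\begin{lemma}\label{lemma:viscous}
There exists $R_\eps\in C^\infty(\R^2)$ with $|R_\eps|\leq1$ such that $\rho_\eps(t,x):=R_\eps(x/t)$ solves
\begin{equation}\label{viscous}
\pa_t\rho_\eps+\nabla\cdot\big(F_\eps[R_\eps](x/t)\big)=2\eps t\Delta\rho_\eps,\qquad t>0,
\end{equation}
and $\rho_\eps(t)\to\rho^\circ$ in $L^1_\loc$ as $t\to0$.
\end{lemma}

\begin{proof}
Consider the map
$$\Phi[R]:=e^{\eps\Delta}\rho^\circ-\int_0^1\nabla\cdot e^{\eps(1-s^2)\Delta}\big(F_\eps[R](\cdot/s)\big)\dif s .$$
For $0<\theta\leq1$ we have $\|\nabla e^{\theta\Delta}F\|_{C^{1/2}}\lesssim\theta^{-3/4}\|F\|_{L^\infty}$. Hence $\Phi$ takes values in a fixed closed ball of $C^{1/2}(\R^2)$. This ball is convex, and compact for locally uniform convergence. If $R_j\to R$ locally uniformly, then $F_\eps[R_j]\to F_\eps[R]$ uniformly, so $\Phi$ is continuous. By the Schauder-Tychonoff theorem it has a fixed point $R_\eps$.

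Since $\rho^\circ$ is homogeneous, rescaling the identity $R_\eps=\Phi[R_\eps]$ gives
$$\rho_\eps(t)=e^{\eps t^2\Delta}\rho^\circ-\int_0^t\nabla\cdot e^{\eps(t^2-s^2)\Delta}\big(F_\eps[R_\eps](\cdot/s)\big)\dif s .$$
This is Duhamel's formula for \eqref{viscous}. In terms of the profile,
\begin{equation}\label{elliptic}
2\eps\Delta R_\eps+y\cdot\nabla R_\eps=\nabla\cdot F_\eps[R_\eps].
\end{equation}
The fields $F_\eps[R_\eps](\cdot/s)$, $0<s\leq1$, are uniformly bounded and supported in $B_{2/\eps}$. Thus $R_\eps-e^{\eps\Delta}\rho^\circ\to0$ as $|y|\to\infty$. It follows that $\rho_\eps(t,x)-e^{\eps t^2\Delta}\rho^\circ(x)\to0$ boundedly as $t\to0$ for $x\neq0$, which gives the initial condition. It also follows that $\limsup_{|y|\to\infty}|R_\eps|\leq1$.

On the open set $\{|R_\eps|>1\}$ the right-hand side of \eqref{elliptic} vanishes, since $V_\eps[R_\eps]$ and $e^\eps$ are divergence-free. By the strong maximum principle this set is empty. Hence $\hat R_\eps=R_\eps$, and $R_\eps$ is smooth by elliptic regularity.
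\end{proof}

\subsection{Entropy estimates}

Write $V_\eps=V_\eps[R_\eps]$. Let $\eta$ be smooth and convex, and let $q'(s)=2s\eta'(s)$. Multiplying \eqref{elliptic} by $\eta'(R_\eps)$ we obtain
\begin{equation}\label{viscous:entropy}
\nabla\cdot\big(\eta(R_\eps)(V_\eps-y)+q(R_\eps)e^\eps\big)+2\eta(R_\eps)
=2\eps\Delta\eta(R_\eps)-2\eps\eta''(R_\eps)|\nabla R_\eps|^2 .
\end{equation}

\begin{lemma}\label{lemma:hyp}
Along any sequence $\eps\to0$, the pairs $(R_\eps,V_\eps)$ satisfy the hypotheses of Theorem \ref{thm:compact}.
\end{lemma}

\begin{proof}
Taking $\eta(s)=s^2$ in \eqref{viscous:entropy} and testing with a cutoff function gives $\eps\int_{B_r}|\nabla R_\eps|^2\leq C_r$ for every $r$. In particular, $\eps\nabla R_\eps\to0$ in $L^2_\loc$.

Fix a ball and let $\eps$ be small. On this ball $e^\eps=e_2$ and
$$\nabla\times(V_\eps+R_\eps e_2)=\pa_1(R_\eps-\phi_\eps*R_\eps).$$
The right-hand side tends to zero in $H^{-1}_\loc$ because
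$$\|R_\eps-\phi_\eps*R_\eps\|_{L^2(B_r)}\leq\eps\|\nabla R_\eps\|_{L^2(B_{r+1})}.$$
Next, drop the last term in \eqref{viscous:entropy} and let $(\eta,q)$ tend to
\begin{equation}\label{pair}
\eta(s)=(s-k)_\pm,\qquad q(s)=(s-k)_\pm(s+k).
\end{equation}
On the same ball this yields \eqref{approx} with error $2\eps\Delta(R_\eps-k)_\pm$, which tends to zero in $H^{-1}_\loc$.
\end{proof}

\section{Proof of the main results and generalizations}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:1}}\label{sec:proof1}

For $M>0$, the map $(\rho,v)\mapsto M(\rho,v)(Mt,x)$ preserves entropy solutions. We may thus assume that $\|\rho^\circ\|_{L^\infty}=1$. By Lemma \ref{lemma:hyp} and Theorem \ref{thm:compact}, we have $(R_\eps,V_\eps)\to(R,V)$ in $L^2_\loc$ along a sequence. The limit satisfies $|R|\leq1$, $\nabla\cdot V=0$ and $\nabla\times(V+Re_2)=0$. On any fixed ball, and for small $\eps$, the field $V_\eps$ coincides with a field whose $\BMO$ norm is bounded by a universal constant. Hence $V\in\BMO$.

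Let $(\eta,q)$ be as in \eqref{pair}, and let $0\leq\varphi\in C_c^\infty(\R^3)$. By Lemma \ref{lemma:viscous},
\begin{multline*}
\int_0^\infty\!\!\int_{\R^2}\Big(\eta(\rho_\eps)\big(\pa_t\varphi+V_\eps(\tfrac xt)\cdot\nabla\varphi+2\eps t\Delta\varphi\big)+q(\rho_\eps)\,e^\eps(\tfrac xt)\cdot\nabla\varphi\Big)\dif x\dif t\\
+\int_{\R^2}\eta(\rho^\circ)\varphi(0,x)\dif x\geq0 .
\end{multline*}
For each $t>0$ the integral in $x$ converges as $\eps\to0$. By \eqref{growth} it is bounded by $C(1+|\log t|)$. Dominated convergence gives \eqref{entropy} for $(\rho,v)=(R,V)(x/t)$. \qed

\subsection{Proof of Theorem \ref{thm:2}}

\textit{Step 1. A moving frame}.
Let $a(t,x)$ be the mean of $v(t)$ over the unit ball centered at $x$. It equals the mean of $V$ over the ball of radius $1/t$ centered at $x/t$. It is continuous for $t>0$ and, since $V\in\BMO$,
$$|a(t,x)|\leq C\big(1+|\log t|+\log(1+|x|)\big).$$
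For $L\geq2$, Carath\'eodory's existence theorem gives a solution on $[0,1]$ of
$$\dot X_L=a(t,L\tau+X_L),\qquad X_L(0)=0 .$$
By Gronwall's inequality, $|X_L|+t|\dot X_L|\leq C\log L$. We set $\xi_L:=X_L(1)$ and
$$\rho_L(t,z):=\rho(t,L\tau+X_L+z),\qquad v_L(t,z):=v(t,L\tau+X_L+z)-\dot X_L .$$
This is an entropy solution on $[0,1)$. Its datum $\rho^\circ(\tau+z/L)$ converges in $L^1_\loc$ to the step with values $\rho_\pm$ on $\{\pm z\cdot n>0\}$. The field $v_L(t)$ has zero mean on $B_1$ and the same $\BMO$ norm as $V$. Hence it satisfies \eqref{growth} uniformly in $L$ and $t$. We have to show that $\rho_L(1,z)\to W(z\cdot n)$.

\textit{Step 2. The normal velocity disappears}.
Fix $t\in(0,1]$ and $k\in\R$, and let $\eta_L=(\rho_L(t)-k)_\pm$. We claim that
\begin{equation}\label{normal}
\eta_L\,v_L(t)\cdot n\to0\quad\text{in distributions on }\R^2 .
\end{equation}
Let $u_L=v_L+\rho_Le_2$. Written in the variable $z$, the inequality \eqref{profile} becomes
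$$\tau\cdot\nabla\eta_L\geq\frac1L\nabla\cdot\Big(\eta_L\big(t(u_L+\dot X_L+ke_2)-X_L-z\big)\Big)+\frac2L\eta_L .$$
The right-hand side tends to zero in $H^{-1}_\loc$. By Murat's lemma, $\nabla\times(\eta_Ln)=\tau\cdot\nabla\eta_L$ is precompact in $H^{-1}_\loc$.

Let $(\bar\rho,\bar v,\bar\eta)$ be any weak limit point of $(\rho_L(t),v_L(t),\eta_L)$. The last inequality, used with both signs and with $k$ outside the range of $\rho$, shows that $\tau\cdot\nabla\bar\rho=0$. Therefore
$$\bar v+\tau_2\bar\rho\,\tau=(\bar v+\bar\rho e_2)-n_2\bar\rho\,n$$
is both divergence-free and curl-free. It belongs to $\BMO$, so it is constant by Liouville's theorem. Thus $\bar v\cdot n$ is constant, and it vanishes because its mean on $B_1$ does. By the div-curl lemma, $\eta_Lv_L\cdot n\to\bar\eta\,\bar v\cdot n=0$. This proves \eqref{normal}.

\textit{Step 3. Reduction to one dimension}.
Let $\nu_{t,z}$ be the Young measure generated by $\rho_L$ on $(0,1)\times\R^2$ along some sequence $L\to\infty$. For every continuous function $F$, self-similarity gives
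$$\big(t\pa_t+(L\tau+X_L-t\dot X_L+z)\cdot\nabla\big)F(\rho_L)=0 .$$
Dividing by $L$ and passing to the limit, we see that $\nu_{t,z}$ depends only on $t$ and $s=z\cdot n$.

We test the entropy inequalities for $\rho_L$ with $\varphi(t,z\cdot n)\Lambda^{-1}\theta(z\cdot\tau/\Lambda)$. Here $\varphi\geq0$ is a test function supported in $\{t<1\}$, $\theta\geq0$ is a test function with $\int\theta=1$, and $\Lambda\geq2$. The term containing $\theta'$ is supported in a rectangle of area $O(\Lambda)$ inside $B_{C\Lambda}$. By H\"older's inequality and \eqref{growth}, this term is $O(\Lambda^{-3/4}\log\Lambda)$ uniformly in $L$. We let $L\to\infty$, using \eqref{normal} and dominated convergence in $t$, and then $\Lambda\to\infty$. Adding the two signs, we arrive at
$$\int_0^1\!\!\int_\R\Big(\langle|\varrho-k|\rangle\pa_t\varphi+n_2\langle|\varrho-k|(\varrho+k)\rangle\pa_s\varphi\Big)\dif s\dif t
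+\sum_\pm\int_{\pm s>0}|\rho_\pm-k|\varphi(0,s)\dif s\geq0 .$$
This says that $\nu$ is a bounded measure-valued entropy solution of $\pa_tw+n_2\pa_s(w^2)=0$ with Riemann datum $\rho_\pm$. Any such solution is the Dirac mass at the Kruzhkov solution \cite{DiP85,EGH95}, which is $W(s/t)$. As the sequence was arbitrary,
$$\rho_L\to W(z\cdot n/t)\quad\text{in }L^1_\loc([0,1]\times\R^2).$$

\textit{Step 4. The time $t=1$}.
By self-similarity, $\rho_L$ is continuous from $(0,1]$ into $L^1_\loc$. For $k\in\R$ and $0\leq\varphi\in C_c^\infty(\R^2)$, the entropy inequality gives
$$\int|\rho_L(1)-k|\varphi\dif z\leq\int|\rho_L(t)-k|\varphi\dif z+C_{k,\varphi}(1-t).$$
We average over $t\in(1-\delta,1)$, and let first $L\to\infty$ and then $\delta\to0$. This yields
$$\limsup_{L\to\infty}\int|\rho_L(1)-k|\varphi\dif z\leq\int|W(z\cdot n)-k|\varphi\dif z .$$
Let $\{\varphi_i\}$ be a finite partition of unity on $B_r$, and let $k_i$ be constants. By the triangle inequality,
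$$\limsup_{L\to\infty}\int_{B_r}|\rho_L(1)-W(z\cdot n)|\dif z\leq2\sum_i\int|W(z\cdot n)-k_i|\varphi_i\dif z .$$
The right-hand side can be made arbitrarily small. \qed

\subsection{Axisymmetric cones}\label{sec:cones}

The system \eqref{MIPM} and its entropy condition make sense in $\R^d$, with $e_d$ in place of $e_2$. We call a function axisymmetric if it is invariant under the orthogonal maps that fix $e_d$.

\begin{thm}
Let $d\geq3$. The conclusion of Theorem \ref{thm:1} holds in $\R^d$ for every bounded axisymmetric $\rho^\circ$ which is constant along rays.
\end{thm}

\begin{proof}
The coefficient $2$ in \eqref{profile} becomes $d$. In Section \ref{sec:reg} we take $\mathcal{T}f=\nabla\Delta^{-1}\pa_df-fe_d$ and
$$(\mathcal{C}_\eps a)_i=\sum_j\pa_j(\chi_\eps\psi_{ij}),\qquad\psi_{ij}(y)=\int_0^1s^{d-2}\big(a_i(sy)y_j-a_j(sy)y_i\big)\dif s .$$
The matrix $\psi$ is antisymmetric and $\sum_j\pa_j\psi_{ij}=a_i$, so this cutoff has the same properties as before, including \eqref{cutoff}. All the operators involved commute with the symmetries. Thus Section \ref{sec:existence} produces axisymmetric approximate profiles. By the John-Nirenberg inequality, they satisfy \eqref{growth} with any finite exponent in place of $4$. Once their compactness is known, Section \ref{sec:proof1} applies without change.

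For the compactness we work in the plane of the variables $(y_1,y_d)$. There the divergence of an axisymmetric field $F$ is $\mu^{-1}\nabla\cdot(\mu F)$, with $\mu=|y_1|^{d-2}$. Away from the axis this differs from the planar divergence by a term of order zero, which is precompact in $H^{-1}_\loc$. Hence Proposition \ref{prop:young} holds. The limits satisfy
$$\nabla\cdot(\mu g_kb_k)+d\,\mu g_k\leq0,\qquad\nabla\cdot(\mu h_kb_k)\leq0\qquad\text{on }\{y_1\neq0\}.$$
Since $U\in L^m_\loc(\R^d)$ for all finite $m$, the pressure is continuous. By H\"older's inequality it belongs to $W^{1,4}_\loc$ of the plane. The two inequalities extend across the axis, because $\delta^{-1}\int_{B_r\cap\{|y_1|<\delta\}}\mu|b_k|\to0$ as $\delta\to0$.

We apply Proposition \ref{prop:overlap} to $\mu g_k$ and $\mu h_k$, with $\kappa=d$ and $|k|<1$. Back in $\R^d$, this gives \eqref{overlap} for $f=g_k\car{\{h_kb_k\neq0\}}$. Let $G(r)=\int_{B_r}f$. On $Z$ the horizontal parts of $U$ and $y$ agree, so the argument for \eqref{thin} gives $G(r)\lesssim r^{d-1}$. For $r\geq2d$ we have
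$$d\,G(r)\leq(1+\tfrac1d)\,rG'(r)+E(r),\qquad E(r)=2\int_{\pa B_r}|U|\car{\{|U|>r/(2d)\}} .$$
The function $E$ is integrable at infinity, by \eqref{growth} with exponent $d+2$. Since $d^2/(d+1)>d-1$, we conclude as in Section \ref{sec:absence} that $G\equiv0$, and that the Young measure is a Dirac mass.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC14} G.~Alberti, S.~Bianchini, G.~Crippa. A uniqueness result for the continuity equation in two dimensions. \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{AFP00} L.~Ambrosio, N.~Fusco, D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem{BB20} S.~Bianchini, P.~Bonicatto. A uniqueness result for the decomposition of vector fields in $\R^d$. \emph{Invent. Math.} 220 (2020).

\bibitem{BG16} S.~Bianchini, N.~A.~Gusev. Steady nearly incompressible vector fields in two-dimension: chain rule and renormalization. \emph{Arch. Ration. Mech. Anal.} 222 (2016).

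\bibitem{CCF21} \'A.~Castro, D.~C\'ordoba, D.~Faraco. Mixing solutions for the Muskat problem. \emph{Invent. Math.} 226 (2021).

\bibitem{CCFG13} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo. Breakdown of smoothness for the Muskat problem. \emph{Arch. Ration. Mech. Anal.} 208 (2013).

\bibitem{CCFGL12} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, M.~L\'opez-Fern\'andez. Rayleigh-Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175 (2012).

\bibitem{CFG25} \'A.~Castro, D.~Faraco, B.~Gebhard. Entropy solutions to macroscopic IPM. arXiv:2309.03637.

\bibitem{CFM22} \'A.~Castro, D.~Faraco, F.~Mengual. Localized mixing zone for Muskat bubbles and turned interfaces. \emph{Ann. PDE} 8 (2022).

\bibitem{CCG11} A.~C\'ordoba, D.~C\'ordoba, F.~Gancedo. Interface evolution: the Hele-Shaw and Muskat problems. \emph{Ann. of Math.} 173 (2011).

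\bibitem{CFG11} D.~C\'ordoba, D.~Faraco, F.~Gancedo. Lack of uniqueness for weak solutions of the incompressible porous media equation. \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{Daf73} C.~M.~Dafermos. Solution of the Riemann problem for a class of hyperbolic systems of conservation laws by the viscosity method. \emph{Arch. Ration. Mech. Anal.} 52 (1973).

\bibitem{DiP85} R.~J.~DiPerna. Measure-valued solutions to conservation laws. \emph{Arch. Ration. Mech. Anal.} 88 (1985).

\bibitem{EGH95} R.~Eymard, T.~Gallou\"et, R.~Herbin. Existence and uniqueness of the entropy solution to a nonlinear hyperbolic equation. \emph{Chinese Ann. Math. Ser. B} 16 (1995).

\bibitem{FS18} C.~F\"orster, L.~Sz\'ekelyhidi Jr. Piecewise constant subsolutions for the Muskat problem. \emph{Comm. Math. Phys.} 363 (2018).

\bibitem{GGHP24} E.~Garc\'ia-Ju\'arez, J.~G\'omez-Serrano, S.~V.~Haziot, B.~Pausader. Desingularization of small moving corners for the Muskat equation. \emph{Ann. PDE} 10 (2024).

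\bibitem{GGNP22} E.~Garc\'ia-Ju\'arez, J.~G\'omez-Serrano, H.~Q.~Nguyen, B.~Pausader. Self-similar solutions for the Muskat equation. \emph{Adv. Math.} 399 (2022).

\bibitem{GO13} N.~Gigli, F.~Otto. Entropic Burgers' equation via a minimizing movement scheme based on the Wasserstein metric. \emph{Calc. Var. Partial Differential Equations} 47 (2013).

\bibitem{JS14} H.~Jia, V.~\v{S}ver\'ak. Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions. \emph{Invent. Math.} 196 (2014).

\bibitem{Kru70} S.~N.~Kruzhkov. First order quasilinear equations in several independent variables. \emph{Mat. Sb.} 81 (1970).

\bibitem{LM26} P.~Luna-Velasco, F.~Mengual. Mixing zone dynamics for the Saffman-Taylor instability with viscosity jump. arXiv:2610.34504.

\bibitem{Mar22} E.~Marconi. The rectifiability of the entropy defect measure for Burgers equation. \emph{J. Funct. Anal.} 283 (2022).

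\bibitem{Mur81} F.~Murat. L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$. \emph{J. Math. Pures Appl.} 60 (1981).

\bibitem{NS21} F.~Noisette, L.~Sz\'ekelyhidi Jr. Mixing solutions for the Muskat problem with variable speed. \emph{J. Evol. Equ.} 21 (2021).

\bibitem{Otto99} F.~Otto. Evolution of microstructure in unstable porous media flow: a relaxational approach. \emph{Comm. Pure Appl. Math.} 52 (1999).

\bibitem{PS12} E.~Paolini, E.~Stepanov. Decomposition of acyclic normal currents in a metric space. \emph{J. Funct. Anal.} 262 (2012).

\bibitem{SCH04} M.~Siegel, R.~E.~Caflisch, S.~Howison. Global existence, singular solutions, and ill-posedness for the Muskat problem. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{Smi94} S.~K.~Smirnov. Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows. \emph{St. Petersburg Math. J.} 5 (1994).

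\bibitem{Sz12} L.~Sz\'ekelyhidi Jr. Relaxation of the incompressible porous media equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012).

\bibitem{Tar79} L.~Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol. IV}. Pitman, 1979.

\end{thebibliography}

\end{document}
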